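\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\title[Global rigidity in finite regularity]{Global rigidity of abelian actions in finite regularity and under H\"older conjugacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

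\begin{document}

\begin{abstract}
Let a $C^r$ action of $\Z^k$, $r>1$, be bi-H\"older conjugate to an action by
nilmanifold automorphisms without rank-one factors. We show that the conjugacy is a
$C^s$ diffeomorphism for every $s<r$ if the action has an Anosov element. On tori no
hyperbolicity assumption is needed. Neither the condition $r>1$ nor the loss of
regularity can be removed.
\end{abstract}

\maketitle

\section{Introduction}

Let $\rho_*$ be an action of $\Z^k$ by automorphisms of a torus or a nilmanifold. It
has \emph{no rank-one factor} if $\Z^k$ contains a copy of $\Z^2$ whose non-zero
elements all act ergodically; see \cite[Lemma 2.9]{rhw} for the equivalence with the
usual definition. Suppose that a homeomorphism $h$ conjugates a $C^r$ action $\rho$ to
$\rho_*$. Such an $h$ exists, for instance, when $\rho$ is an action on a torus with
an Anosov element and $\rho_*$ is its linearization. We ask how smooth $h$ must be.
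Here $r$ is a real number or $\infty$, and a map is said to be $C^{r-}$ if it is $C^s$
for all $s<r$. In particular $C^{\infty-}=C^\infty$.

\begin{theorem}\label{anosov}
Let $r>1$ and let $\rho$ be a $C^r$ action of $\Z^k$, with an Anosov element, on a
manifold homeomorphic to an infranilmanifold. If the linearization of $\rho$ has no
rank-one factor, then $\rho$ is conjugate to it by a $C^{r-}$ diffeomorphism.
\end{theorem}

On tori the Anosov element is needed only to produce a H\"older conjugacy.

\begin{theorem}\label{holder}
Let $\rho_*$ be an action of $\Z^k$ by automorphisms of $\T^N$ without rank-one
factors, and let $\rho$ be a $C^r$ action on a closed manifold, $r>1$. Then every
bi-H\"older conjugacy between $\rho$ and $\rho_*$ is a $C^{r-}$ diffeomorphism.
\end{theorem}

In Theorem~\ref{holder} the action $\rho$ is not assumed to preserve a splitting, a
smooth foliation or a volume, and $\rho_*$ need not contain a hyperbolic matrix. As
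far as we know the statement is new even for $r=\infty$.

Both theorems are sharp in $r$. No linear action is rigid in class $C^1$, and for
every rational $r$ there are examples in which the conjugacy is not $C^r$. For a
given hyperbolic $\rho_*$, on the other hand, the conjugacy is exactly $C^r$ for all
but finitely many non-integer $r$. See Theorems~\ref{main} and~\ref{sharp}.

We have not been able to settle two natural extensions.

\begin{problem}
Does Theorem~\ref{holder} hold for conjugacies that are only homeomorphisms? Does it
hold on nilmanifolds?
\end{problem}

The first global rigidity theorem with a single Anosov element is due to Rodriguez
Hertz \cite{rh}. It treats $C^2$ actions on tori under four hypotheses on $\rho_*$:
the eigenvalues are simple and the coarse Lyapunov spaces are eigenspaces, the
eigenvalues on each eigenspace are dense, the Weyl chambers are rich, and a bunching
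inequality holds. The density hypothesis alone excludes rank-one factors, so
Theorem~\ref{anosov} contains that result. Fisher, Kalinin and Spatzier \cite{fks}
proved global rigidity without rank-one factors, assuming an Anosov element in every
Weyl chamber. Rodriguez Hertz and Wang \cite{rhw} then showed that one Anosov element
is enough, which is the case $r=\infty$ of Theorem~\ref{anosov}. These two papers
concern $C^\infty$ actions. They estimate distributional derivatives of high order
and then recover classical ones, and this step is not available for a $C^2$ or
$C^{1+\alpha}$ action.

Less is known without an Anosov element. Gogolev \cite{go} found a diffeomorphism
that is H\"older conjugate to an Anosov one and is not Anosov, so the hyperbolicity
in Theorem~\ref{holder} has to come from the higher rank. For non-hyperbolic toral
actions Damjanovi\'c and Katok \cite{dk} proved local rigidity under perturbations
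that are small with many derivatives. Sandfeldt \cite{sa} has global results for some
partially hyperbolic actions with one-dimensional center. For a single Anosov
diffeomorphism, recent work \cite{ksa,w} obtains $C^{1+\alpha}$ conjugacies from an
assumption on the periodic data.

We borrow several ideas. Playing exponential mixing against the slow growth of
elements near a Weyl chamber wall comes from \cite{fks}. Crossing the walls one at a
time, by studying one component of $h$ along stable leaves, comes from \cite{rhw}.
The comparison of Lyapunov exponents under a H\"older conjugacy comes from \cite{rh}.
The passage from constant exponents to a dominated splitting adapts an argument of
DeWitt and Gogolev \cite{dg}. There are three new steps. First, we average over nearby
leaves to approximate a component of $h$ \emph{uniformly} by smooth maps, which costs
no derivatives. Second, a degree argument shows that this component is a submersion.
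Third, measure rigidity \cite{el} and the volumes of Bowen balls give uniform partial
hyperbolicity.

Section~\ref{defs} contains the definitions and the main theorem, and
Section~\ref{tools} some preliminary lemmas. The three steps are carried out in
Sections~\ref{along}, \ref{wall} and~\ref{ph}. Section~\ref{examples} gives the
examples. The proof is assembled in Section~\ref{final}, which can be read first as
an outline.

\section{Definitions and main theorem}\label{defs}

\subsection{Definitions}

\subsubsection{Conjugacies}
Let $M$ be a closed smooth manifold and $X=G/\Gamma$ a compact nilmanifold of
dimension $N$. The group $G$ is simply connected, with Lie algebra $\fg$ and a right
invariant metric, and $m$ is the Haar probability measure on $X$. We use the same
symbol for an automorphism of $X$, of $G$ and of $\fg$. A conjugacy is a
homeomorphism $h:M\to X$ with $h\circ\rho(n)=\rho_*(n)\circ h$ for all $n$. We write
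$\Phi=h^{-1}$, and $\theta\in(0,1)$ is a common H\"older exponent of $h$ and $\Phi$.
We also fix $0<\beta<\min(1,r-1)$.

In the setting of Theorem~\ref{anosov}, the theorems of Franks, Manning and Walters
\cite{fr,ma,wa} give a bi-H\"older conjugacy to an affine action, the linearization;
see \cite[\S1 and \S3.1]{fks}. The Anosov element corresponds to a hyperbolic affine
map, whose fixed points form a finite invariant set. After passing to a finite index
subgroup and to finite covers, and moving the base point, the linearization becomes an
action by automorphisms of a nilmanifold. The hypothesis on rank-one factors refers to
this action. These changes do not affect the regularity of $h$.

\subsubsection{Lyapunov exponents}
There is an invariant splitting $\fg=\bigoplus\fg_\chi$ into \emph{Lyapunov spaces}.
The \emph{exponents} $\chi$ are linear functionals on $\R^k$, and the eigenvalues of
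$\rho_*(n)$ on $\fg_\chi$ have modulus $e^{\chi(n)}$. One has
$[\fg_\chi,\fg_{\chi'}]\subset\fg_{\chi+\chi'}$. The \emph{Weyl chambers} are the
components of the complement of the kernels of the non-zero exponents. For a chamber
$\cC$ let $\fg^s_\cC$ and $\fg^u_\cC$ be the sums of the $\fg_\chi$ with $\chi<0$ and
$\chi>0$ on $\cC$, and let $\fg^c=\fg_0$. The corresponding subgroups are $G^s_\cC$,
$G^u_\cC$ and $G^c$. When we write $n\in\cC$, we mean that $n$ is a lattice point.

The \emph{growth rate} of a map $F$ of a vector bundle is
$\lim_j\frac1j\log\sup\|F^j\|$. A continuous invariant bundle is \emph{hyperbolic} if
it is the sum of a uniformly contracted and a uniformly expanded subbundle. We use the
standard fact that a bundle is hyperbolic if it has an invariant subbundle which is
hyperbolic and has hyperbolic quotient.

\subsubsection{Leaves}
Let $S=\exp\fs$ be a connected $\rho_*$-invariant subgroup acting freely on $X$, for
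example a subgroup of some $G^s_\cC$. Put $W^S(x)=\Phi(Sh(x))$, and let
$W^S_\loc(x)$ be the part corresponding to a small fixed ball in $S$. For
$y\in W^S(x)$ define $\sigma(y,x)\in S$ by $h(y)=\sigma(y,x)h(x)$. Then
\begin{equation}\label{cocycle}
\sigma(y,x)=\sigma(y,x')\sigma(x',x),\qquad
\sigma(\rho(n)y,\rho(n)x)=\rho_*(n)\sigma(y,x).
\end{equation}
A family of maps or discs is \emph{uniformly $C^{r-}$} if it is bounded in $C^s$ for
each $s<r$. We call $S$ \emph{regular} if the $W^S_\loc(x)$ are uniformly $C^{r-}$
discs tangent to a continuous distribution $E^S$.

\begin{definition}
A chamber $\cC$ is \emph{good} if for some $n\in\cC$ the map $f=\rho(n)$ has a
continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ such that $E^s$ is
uniformly contracted, $E^u$ is uniformly expanded, and $Df^{\pm1}$ have growth rate
zero on $E^c$. We allow $E^c=0$.
\end{definition}

In that case $E^s$ is H\"older continuous, and it is tangent to the strong stable
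foliation, whose leaves are uniformly $C^{r-}$ \cite{hps}. These leaves are
characterized by exponential convergence of orbits, a property that $h$ and $\Phi$
preserve. Hence $G^s_\cC$ is regular and $E^s$ is its distribution. The chamber
$-\cC$ is also good, so the same holds for $G^u_\cC$ and $E^u$.

\subsection{Main theorem}

\begin{theorem}\label{main}
Let $1<r\le\infty$. Let $\rho$ be a $C^r$ action of $\Z^k$ on $M$, let $\rho_*$ be an
action by automorphisms of $X$ without rank-one factors, and let $h$ be a bi-H\"older
conjugacy between them. Assume one of the following:
\begin{enumerate}[i)]
\item $\rho$ has an Anosov element;
\item $X$ is a torus.
\end{enumerate}
Then $h$ is a $C^{r-}$ diffeomorphism. If moreover $r$ is finite and not an integer,
and $\chi'\neq r\chi$ for all exponents $\chi,\chi'$ of $\rho_*$, then $h$ is a $C^r$
diffeomorphism.
\end{theorem}

This contains Theorems~\ref{anosov} and~\ref{holder}.

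\begin{theorem}\label{sharp}
\begin{enumerate}[a)]
\item Let $\rho_*$ be an action by automorphisms of $\T^N$ without rank-one factors.
There are $C^1$ actions, arbitrarily $C^1$-close to $\rho_*$ on a generating set, that
are bi-H\"older conjugate but not $C^1$ conjugate to $\rho_*$.
\item For each rational $r\ge1$ there is a $C^r$ action of $\Z^2$ on $\T^6$, with
Anosov elements, whose linearization has no rank-one factor and which is not $C^r$
conjugate to its linearization.
\end{enumerate}
\end{theorem}

To prove that $h$ is $C^{r-}$ we may restrict to a subgroup $\Z^2$ whose non-zero
elements are ergodic. In case i) this subgroup can be chosen to contain the Anosov
element $n_0$. Indeed, let $\zeta_i$ be the eigenvalue characters of $\rho_*$ on
$\fg/[\fg,\fg]$, and let $K_i$ be the group of those $n$ for which $\zeta_i(n)$ is a
root of unity. By Parry's criterion \cite{pa}, $\rho_*(n)$ is ergodic exactly when
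$n\notin\bigcup K_i$, so each $K_i$ has rank at most $k-2$. The automorphism
$\rho_*(n_0)$ is expansive, hence hyperbolic, so $n_0$ is not in the span of any
$K_i$. Choose $n_1$ outside the spans of the sets $K_i\cup\{n_0\}$. Then $n_0$ and
$n_1$ generate the required subgroup.

\emph{In Sections~\ref{tools}--\ref{ph} we assume that $k=2$ and that $\rho_*(n)$ is
ergodic for all $n\ne0$.} The constants $C,c>0$ may depend on the chosen $n$,
$\epsilon$ and $s$. They do not depend on base points, on the number of iterates or on
the scale $\delta$.

\section{Cocycles, volume and contraction}\label{tools}

\begin{theorem}[Gorodnik and Spatzier \cite{gs}]\label{mixing}
For each $\theta>0$ there is $\eta>0$ such that for all $\phi,\Psi\in C^\theta(X)$ and
$n\in\Z^2$,
\[
\Bigl|\int(\phi\circ\rho_*(n))\,\Psi\,dm-\int\phi\,dm\int\Psi\,dm\Bigr|
\le Ce^{-\eta|n|}\|\phi\|_{C^\theta}\|\Psi\|_{C^\theta},
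\]
with $C$ independent of $n$.
\end{theorem}

Let $\psi_\delta$ be a smooth probability density on $G$, supported in the
$\delta$-ball about the identity, with $C^j$ norm $O(\delta^{-N-j})$. Let
$\psi_\delta^y$ be the density of its image in $X$ under $g\mapsto gy$. A
\emph{$\delta$-bump at $y$} is a probability density on $X$ that is supported in
$B(y,\delta)$ and has Lipschitz norm $O(\delta^{-N-1})$.

The next lemma rests on the higher rank trick of Katok and Spatzier \cite{ks}. We give
a proof because we need H\"older cocycles over non-hyperbolic actions.

\begin{lemma}\label{livsic}
Every H\"older cocycle $\kappa:\Z^2\times X\to\R$ over $\rho_*$ has the form
$\kappa(n,\cdot)=\ell(n)+u\circ\rho_*(n)-u$, with $\ell$ a homomorphism and $u$
H\"older.
\end{lemma}

\begin{proof}
Subtracting a homomorphism, assume that each $\kappa(n,\cdot)$ has mean zero. Let
$A,B$ be the generators of the action, and $\phi,\phi'$ the corresponding values of
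the cocycle. Since $\phi\circ B-\phi=\phi'\circ A-\phi'$, for Lipschitz $\Psi$ the sum
$\sum_{j\in\Z}\int(\phi\circ A^jB^l)\Psi\,dm$ does not depend on $l$. By
Theorem~\ref{mixing} it tends to $0$ as $l\to\infty$, so it vanishes. Hence
\[
u(\Psi)=-\sum_{j\ge0}\int(\phi\circ A^j)\Psi\,dm=\sum_{j<0}\int(\phi\circ A^j)\Psi\,dm
\]
defines a distribution with $u\circ A-u=\phi$ and
$|u(\Psi)|\le C\|\Psi\|_{\mathrm{Lip}}$. It suffices to show that $u$ is a H\"older
function. For then $\kappa(n,\cdot)-u\circ\rho_*(n)+u$ is $A$-invariant, and so
constant.

Let $\Psi$ be a $\delta$-bump at $y$ and put $\delta'=\delta^{1/(N+3)}$. For $g\in G$
of size $O(\delta')$ let $g\Psi$ be the translate of $\Psi$ by $g$. If $g$ is in the
center-stable subgroup of $A$, then $A^jg$ has size $O(j^N\delta')$ for $j\ge1$. Cut
the first series at a large multiple of $\log(1/\delta)$. Using the H\"older
continuity of $\phi$ for the initial terms and Theorem~\ref{mixing} for the others,
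we get
\[
|u(g\Psi)-u(\Psi)|\le C\delta^c .
\]
The second series gives the same bound for $g$ in the unstable subgroup. Every $g$ of
size $\delta'$ is a product of two such elements, so the bound holds for it too.

Averaging against $\psi_{\delta'}(g)$ gives $u(\Psi)=\int U\Psi\,dm+O(\delta^c)$,
where $U(y')=u(\psi^{y'}_{\delta'})$. The Lipschitz constant of $U$ is
$O(\delta'^{-N-2})$. Decreasing $c$, we obtain $u(\Psi)=U(y)+O(\delta^c)$ for every
$\delta$-bump at $y$. In particular
$|u(\psi^y_\delta)-u(\psi^{y'}_{\delta/2})|\le C\delta^c$ when $d(y,y')\le\delta$. So
the functions $y\mapsto u(\psi^y_{2^{-i}})$ converge uniformly to a H\"older function,
and this function represents $u$.
\end{proof}

\begin{lemma}\label{leafvol}
Let $\cC$ be good and $S=G^s_\cC$. For all compact $K\subset S$ and all $y\in X$, the
volume of $\Phi(Ky)$ in its leaf is comparable to the Haar measure $|K|$, with uniform
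constants.
\end{lemma}

\begin{proof}
Let $f=\rho(n)$ and $A=\rho_*(n)$, with $n\in\cC$. Apply Lemma~\ref{livsic} to the
logarithm of the Jacobian along $E^S$. It shows that the Jacobian of $f^j$ along $E^S$
is comparable to $e^{-aj}$ for some $a$. So if $O$ is a fixed bounded symmetric
neighborhood of the identity in $S$, then $\vol\Phi(A^j(O)y)\asymp e^{-aj}$, uniformly
in $y$ and $j\ge0$. Also $|A^j(O)|\asymp e^{-a_*j}$ for some $a_*$.

Take a maximal family of points $s_i\in K$ for which the sets $A^j(O)s_i$ are
disjoint. The sets $A^j(O^2)s_i$ then cover $K$. Counting the $s_i$ gives
\[
\vol\Phi(Ky)\le Ce^{(a_*-a)j}|A^j(O)K|,\qquad
\vol\Phi(A^j(O)Ky)\ge ce^{(a_*-a)j}|K| .
\]
Let $j\to\infty$. Taking for $K$ a ball, we find $a=a_*$. The lemma then follows for
every $K$.
\end{proof}

\begin{lemma}\label{contract}
If $S$ is regular and all exponents of $\fs$ are negative at $n$, then $f=\rho(n)$
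contracts $E^S$ uniformly.
\end{lemma}

\begin{proof}
As $\Phi$ is H\"older, $\operatorname{diam}f^j(W^S_\loc(x))\le Ce^{-\kappa j}$ for some
$\kappa>0$. Suppose that the growth rate $\lambda$ of $Df|E^S$ is non-negative. By
submultiplicativity, for each $j$ there is a point $x$ with
$\|D_xf^j|E^S\|\ge e^{\lambda j}$. Let $F_j$ be $f^j$ written in leaf charts centered
at $x$ and $f^jx$. The chain rule and a telescoping sum give, for any $\epsilon>0$,
\[
\|DF_j(t)-DF_j(0)\|\le Cje^{(1+\beta)(\lambda+\epsilon)j}|t|^\beta .
\]
Fix $0<\tau<\kappa$ and $\epsilon<\beta\tau/(1+\beta)$. Take $t$ of length
$e^{-(\lambda+\tau)j}$ in the most expanded direction. Then
$|F_j(t)|\ge ce^{-\tau j}-Cje^{(1+\beta)(\epsilon-\tau)j}$. For large $j$ this exceeds
$Ce^{-\kappa j}$, a contradiction.
\end{proof}

We use two classical facts about $C^s$ for non-integer $s$, both with estimates of the
norm; see \cite{kr}. The first is the \emph{converse of Taylor's theorem}: a function
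is $C^s$ if at each point it agrees up to $O(|t|^s)$, uniformly, with a polynomial of
degree $\lfloor s\rfloor$ with bounded coefficients. The second is Bernstein's
theorem: a function that is uniformly $C^s$ in each of two groups of variables is
$C^s$. The next lemma holds for any $k$.

\begin{lemma}\label{bernstein}
Let $s$ be non-integer and let $S$ be a connected invariant subgroup. Suppose that the
curves $t\mapsto\Phi(\exp(tv)y)$, $|t|\le1$, are $C^s$ uniformly in $y$, for every $v$
in every space $\fs\cap\fg_\chi$. Then $\Phi$ is uniformly $C^s$ along the orbits of
$S$.
\end{lemma}

\begin{proof}
The terms of the lower central series of $\fs$ are invariant. So $\fs$ has a basis
$v_i$, with each $v_i$ in a Lyapunov space, such that every
$\fs_j=\operatorname{span}(v_1,\dots,v_j)$ is an ideal. Parametrize the local orbits
of $\exp\fs_{j+1}$ by $(t,w)\mapsto\exp(tv_{j+1})\exp(w)y$, $w\in\fs_j$. For fixed $t$
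this is a smooth parametrization of an orbit of $\exp\fs_j$. Apply Bernstein's theorem
and induct on $j$.
\end{proof}

\section{Smoothness along leaves}\label{along}

\begin{proposition}\label{key}
Let $S$ be regular, let $S_0$ be a connected invariant normal subgroup of $S$, and let
$\fq=\fs/\fs_0$. Suppose that for every $\epsilon>0$ there is $n\ne0$ such that the
growth rates of $D\rho(n)$ on $E^S$, of $\rho_*(n)$ on $\fs$ and of $\rho_*(-n)$ on
$\fq$ are all less than $\epsilon|n|$. Then the maps
\[
W^S_\loc(x)\ni y\longmapsto\xi(y,x):=\log\bigl(\sigma(y,x)S_0\bigr)\in\fq
\]
are uniformly $C^{r-}$.
\end{proposition}

\begin{proof}
We argue by induction on $\dim\fq$, the case $\fq=0$ being trivial. Let $\fz\neq0$ be
the center of $\fq$. By induction $\xi \bmod\fz$ is uniformly $C^{r-}$ on local leaves.
Fix non-integers $1<s<s'<r$. Below, $K$ denotes constants that depend only on $s'$ and
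$G$.

\emph{Step 1: $\xi$ is a H\"older function on $M$ plus a smooth remainder.} Cover $X$
by finitely many small flow boxes for the action of $S$, each with a smooth
transversal. Let $U_i$ be their images under $\Phi$, and let $p_i$ be a smooth
partition of unity on $M$ subordinate to the $U_i$. For $y\in U_i$ let $c_i(y)$ be the
point where the plaque of $y$ meets the image of the transversal. Define
\[
b(y)=\sum_ip_i(y)\,\xi(y,c_i(y)),\qquad R_x(y)=\xi(y,x)-b(y)\quad(y\in W^S(x)).
\]
Each $\xi(y,c_i(y))$ is a smooth function of $h(y)$, so $\tilde b=b\circ\Phi$ is
$\theta$-H\"older on $X$. We have
\[
R_x(y)=\sum_i p_i(y)\bigl[\xi(y,x)-\xi(y,c_i(y))\bigr],
\]
and $c_i$ is constant on plaques. By \eqref{cocycle} and the Campbell--Hausdorff
formula, $\xi(y,x)-\xi(y,c_i)$ is a polynomial in $\xi(c_i,x)$ and in the class of
$\xi(y,c_i)$ modulo $\fz$. Therefore
\begin{equation}\label{rem}
\|R_x\|_{C^{s'}(W^S_\loc(y))}\le C\bigl(1+|\log\sigma(y,x)|\bigr)^K .
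\end{equation}

\emph{Step 2: nearby leaves.} Fix $x$. For small $g\in G$ let $x_g=\Phi(gh(x))$. In a
smooth chart centered at $x$, parametrize the local leaves through the points $x_g$ as
graphs $\gamma_g:D\to W^S(x_g)$ over one fixed disc $D$. The $\gamma_g$ are bounded in
$C^{s'}$. Put $s_g(t)=\sigma(\gamma_g(t),x_g)$, so that
$h(\gamma_g(t))=s_g(t)\,g\,h(x)$.

Let $g$ have size at most $\delta$. The point $\Phi(s_e(t)gh(x))$ lies in the local
leaf of $x_g$, within $C\delta^\theta$ of $\gamma_e(t)$. The graphs are uniformly
Lipschitz, so $d(\gamma_g(t),\gamma_e(t))\le C\delta^\theta$. Applying $h$, we get
\begin{equation}\label{near}
d(s_g(t),s_e(t))\le C\delta^{\theta^2}.
\end{equation}
The same argument shows that $\gamma_g$ depends continuously on $g$. By
\eqref{cocycle} it is enough to bound the $C^s$ norm of $u(t)=\xi(\gamma_e(t),x)$ on
$D$.

\emph{Step 3: averaging.} Let $\epsilon$ be small and let $n$ be as in the hypothesis.
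Put $f=\rho(n)$ and $A=\rho_*(n)$. For large $j$ put $T=j|n|$ and
$\delta=e^{-\eta T/(N+2)}$, with $\eta$ from Theorem~\ref{mixing}. By \eqref{cocycle},
\[
\xi(\gamma_g(t),x_g)=A^{-j}R_{f^jx_g}\bigl(f^j\gamma_g(t)\bigr)
+A^{-j}\,\tilde b\bigl(A^j(s_g(t)gh(x))\bigr).
\]
Integrate this identity against $\psi_\delta(g)\,dg$. By \eqref{near} the left side
becomes $u(t)+O(\delta^{\theta^2})$.

In the last term, $A^j$ expands $\fs$ by at most $Ce^{\epsilon T}$. So replacing
$s_g(t)$ by $s_e(t)$ changes the value of $\tilde b$ by
$O((e^{\epsilon T}\delta^{\theta^2})^\theta)$. After this replacement we are
integrating $\tilde b\circ A^j$ against a $C\delta$-bump. By Theorem~\ref{mixing} the
integral is $\int\tilde b\,dm+O(e^{-\eta T}\delta^{-N-1})$. Thus, if we set
\[
u_j(t)=A^{-j}\int R_{f^jx_g}\bigl(f^j\gamma_g(t)\bigr)\psi_\delta(g)\,dg
+A^{-j}\int\tilde b\,dm ,
\]
then
\begin{equation}\label{approx}
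\|u-u_j\|_{C^0}\le Ce^{(2\epsilon-\kappa)T},\qquad\kappa=\frac{\theta^3\eta}{N+2}.
\end{equation}
The point is that $\kappa$ does not depend on $\epsilon$ or $n$.

We have $\|Df^j|E^S\|\le Ce^{\epsilon T}$. By the chain rule, the $C^{s'}$ norm of
$f^j$ along the leaves is at most $Ce^{K\epsilon T}$. Moreover
$\sigma(f^j\gamma_g(t),f^jx_g)=A^js_g(t)$ has logarithm of size $O(e^{\epsilon T})$.
With \eqref{rem} this gives
\begin{equation}\label{norms}
\|u_j\|_{C^{s'}}\le Ce^{K\epsilon T}.
\end{equation}
Interpolating between \eqref{approx} and \eqref{norms},
\[
\|u_{j+1}-u_j\|_{C^s}\le C\exp\Bigl(\bigl[(2\epsilon-\kappa)(1-s/s')+K\epsilon\bigr]T\Bigr).
\]
If $\epsilon$ is small enough, these bounds are summable in $j$. Hence $u$ is $C^s$,
with a bound independent of $x$.
\end{proof}

\section{Crossing a wall}\label{wall}

Let $\cC$ be a good chamber and let $\cC'$ be adjacent to it along the ray through
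$z\in\R^2$. Put $S=G^s_\cC$. Write $\fs=\fs_0\oplus\fv$, where $\fs_0$ is the sum of
the $\fg_\chi\subset\fs$ with $\chi(z)<0$, and $\fv$ is the sum of those with
$\chi(z)=0$. Then $\fs_0$ is an ideal and $\fv$ is a subalgebra, which we identify
with $\fs/\fs_0$. On $\cC'$ the exponents of $\fs_0$ are negative and those of $\fv$
are positive.

\begin{proposition}\label{cross}
\begin{enumerate}[a)]
\item For every $n'\in\cC'$ the bundle $E^S$ is hyperbolic for $\rho(n')$.
\item The maps $v\mapsto\Phi(\exp(v)y)$, $y\in X$, are uniformly $C^{r-}$ on the unit
ball of $\fv$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\fv=0$, this follows from Lemma~\ref{contract}. So let $q=\dim\fv>0$. By
Lemma~\ref{contract}, $\rho(n)$ contracts $E^S$ for every $n\in\cC$. Taking $n$ with
direction close to that of $z$, we see that Proposition~\ref{key} applies to $S$ and
$S_0=\exp\fs_0$.

Let $L_x:E^S(x)\to\fv$ be the derivative of $\xi(\cdot,x)$ at $x$. It is continuous in
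$x$, by the uniform $C^{1+\beta}$ bound and the Arzel\`a--Ascoli theorem. For $y$ in
the leaf of $x$, the map $L_y$ is the right logarithmic derivative of
$\sigma(\cdot,x)S_0$ at $y$. So $L$ is uniformly $\beta$-H\"older along leaves. By
\eqref{cocycle},
\begin{equation}\label{equiv}
L_{\rho(n)x}\circ D_x\rho(n)=\rho_*(n)\circ L_x\qquad(n\in\Z^2).
\end{equation}
We claim that every $L_x$ is onto. Let $J(x)=\|\bigwedge^qL_x\|$, and suppose that
$J(x)=0$.

We first show that $J$ vanishes on $W^{S_0}_\loc(x)$. Let $y$ be a point of this set.
Take $n\in\cC$ with direction close to $z$, and put $f=\rho(n)$ and $T=j|n|$. Then
$d(f^jy,f^jx)\le Ce^{-\tau T}$, where $\tau>0$ stays fixed as the direction of $n$
approaches $z$. By \eqref{equiv} we have $J(f^jx)=0$, and so
$J(f^jy)\le Ce^{-\beta\tau T}$. The growth rate of $\rho_*(-n)$ on $\fv$ is less than
$\epsilon|n|$, with $\epsilon$ as small as we wish. Using \eqref{equiv} again,
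$J(y)\le Ce^{(q\epsilon-\beta\tau)T}$, which tends to $0$.

Now fix a small $a>0$ and consider the tubes
\[
U_\delta=\bigl\{\Phi(\exp(w)\exp(v)h(x)):\ w\in\fs_0,\ |w|\le a,\ v\in\fv,\
|v|\le\delta\bigr\}.
\]
By Lemma~\ref{leafvol}, $\vol U_\delta\le C\delta^q$. By the previous paragraph,
$\sup_{U_\delta}J\to0$ as $\delta\to0$. Regard $w$ and $v=\xi(\cdot,x)$ as functions on
$U_a$. The function $v$ is $C^1$, while $w$ is only known to be continuous. Choose a
$C^1$ function $\tilde w$, independent of $\delta$, with $|\tilde w-w|<a/2$. By
Brouwer's theorem, on each slice $\{v=\mathrm{const}\}$ the function $\tilde w$ takes
every value in the ball of radius $a/2$. So the $C^1$ map $(\tilde w,v)$ sends
$U_\delta$ onto a set of measure at least $c\delta^q$. Its Jacobian is at most $CJ$.
The area formula gives $c\delta^q\le C\delta^q\sup_{U_\delta}J$, which is false for
small $\delta$. This proves the claim.

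By compactness $J$ is bounded below. The local leaves of $W^{S_0}$ are level sets of
the submersions $\xi(\cdot,x)$. Hence $S_0$ is regular and $E^{S_0}=\ker L$. For
$n'\in\cC'$, Lemma~\ref{contract} shows that $\rho(n')$ contracts $\ker L$, and
\eqref{equiv} shows that it expands $E^S/\ker L$. This proves a).

Write $E^S=\ker L\oplus E'$ for the hyperbolic splitting. Apply the Hadamard--Perron
theorem to the maps that $\rho(n')$ induces between local leaves of $W^S$. It gives
uniformly $C^{r-}$ discs tangent to $E'$. The disc through $x$ consists of the points
of $W^S_\loc(x)$ whose backward orbit stays close, within the leaves, to that of $x$.
By \eqref{cocycle} these are the points $\Phi(\exp(v)h(x))$ with $v\in\fv$ small. The
restriction of $\xi(\cdot,x)$ to this disc is uniformly $C^{r-}$, with uniformly
invertible derivative at $x$. Its inverse is $v\mapsto\Phi(\exp(v)h(x))$. This proves
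b) on a small ball of fixed size, and hence on the unit ball.
\end{proof}

\begin{corollary}\label{allanosov}
If $\rho$ has an Anosov element, then every chamber is good.
\end{corollary}

\begin{proof}
Suppose that $\cC$ contains an Anosov element, with splitting $E^s\oplus E^u$, and let
$\cC'$ be adjacent to $\cC$. Apply a) to the pairs $(\cC,\cC')$ and $(-\cC,-\cC')$.
Both $E^s$ and $E^u$ are hyperbolic for $\rho(n')$, $n'\in\cC'$, so $\rho(n')$ is
Anosov. Every chamber is reached in finitely many such steps.
\end{proof}

\section{Partial hyperbolicity from a H\"older conjugacy}\label{ph}

In this section $X=\T^N$. Fix any chamber $\cC$ and any $n\in\cC$, and put $f=\rho(n)$
and $A=\rho_*(n)$. Let $d_s$ and $d_u$ be the dimensions of $\fg^s_\cC$ and
$\fg^u_\cC$. By Kronecker's theorem an ergodic toral automorphism has eigenvalues on
both sides of the unit circle, so $d_s,d_u>0$. Let $\Lambda_*$ be the sum of the
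positive Lyapunov exponents of $A$. We refer to \cite{bp} for Pesin theory.

The first lemma is a variant of \cite[Proposition 3.1]{rh}.

\begin{lemma}\label{index}
There is $\kappa>0$ such that every ergodic $f$-invariant measure has $d_s$ exponents
that are at most $-\kappa$, and $d_u$ exponents that are at least $\kappa$. Its other
exponents are zero.
\end{lemma}

\begin{proof}
Let $\kappa=\theta\min|\chi(n)|$, the minimum being over $\chi\neq0$. Let $x$ be
typical, and let $0<\tau<\kappa$ be such that $-\tau$ is not an exponent. By the stable
manifold theorem \cite{ru}, the set of $y$ with
$\limsup\frac1j\log d(f^jy,f^jx)<-\tau$ is an immersed manifold. Its dimension is the
number of exponents less than $-\tau$. Since $h$ is bi-H\"older, this set equals
$\Phi(h(x)+\fg^s_\cC)$, which has topological dimension $d_s$. Now let $\tau$ vary,
and repeat the argument for $f^{-1}$.
\end{proof}

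\begin{theorem}[Einsiedler and Lindenstrauss {\cite[Theorem 1.3]{el}}]\label{elthm}
Let $\mu$ be an ergodic invariant probability measure for an action of $\Z^2$ by
automorphisms of $\T^N$ without rank-one factors. Then there is a finite index
subgroup $\Sigma\subset\Z^2$ such that $\mu$ is the average of finitely many mutually
singular $\Sigma$-ergodic measures $\mu_j$ with the following property. Each $\mu_j$ is
invariant under translation by a closed $\Sigma$-invariant subgroup $G_j$, and its
projection to $\T^N/G_j$ has zero entropy for every element of $\Sigma$.
\end{theorem}

\begin{lemma}\label{haar}
The measure $\Phi_*m$ has a continuous positive density.
\end{lemma}

\begin{proof}
By Lemma~\ref{livsic}, applied to the logarithm of the Jacobian, there is a
probability measure $\nu$ with continuous positive density that each element of $\rho$
multiplies by a constant. The constant must be $1$. We show that almost every ergodic
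component of $h_*\nu$ equals $m$.

By Pesin's absolute continuity theorem, the conditional measures of $\nu$ on the
unstable manifolds of $f$ are equivalent to the leaf volumes. By the Hopf argument, a
set that is invariant under a power of $f$ is, modulo zero, a union of unstable
manifolds. So this property of the conditional measures passes to almost every ergodic
component of $\nu$ for the $\Z^2$-action. It then passes to the measures
$\Phi_*\mu_j$, where the $\mu_j$ are given by Theorem~\ref{elthm} for the image of
that component.

Suppose that $G_j\ne\T^N$ for some $j$, and let $\pi:\T^N\to Y=\T^N/G_j$ be the
projection. A power of $A$ induces an ergodic automorphism $\bar A$ of the torus $Y$.
In particular $\bar A$ has non-trivial unstable leaves, so $\pi$ is not constant on any
open subset of an unstable leaf of $A$.

Since $\pi_*\mu_j$ has zero entropy, some set $Y_0$ of full measure meets each unstable
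leaf of $\bar A$ at most once. To see this, take a finite partition of small diameter
such that the $\delta$-neighborhood of its boundary has measure $O(\delta)$. By the
Borel--Cantelli lemma, two typical points of one unstable leaf have the same itinerary
in the distant past. By zero entropy they have the same itinerary at all times, and so
they coincide.

Thus there is a local unstable manifold $D$ of $f$ such that $\pi\circ h$ sends almost
every point of $D$ into $Y_0$. The set $\pi(h(D))$ lies in one unstable leaf, so
$\pi\circ h$ is constant on $D$. But $\dim D=d_u$ by Lemma~\ref{index}, so $h(D)$ is
open in an unstable leaf of $A$, by invariance of domain. This is a contradiction.
Hence $G_j=\T^N$ and $\mu_j=m$ for all $j$.
\end{proof}

\begin{lemma}\label{sum}
For every ergodic $f$-invariant measure, the sum $\Lambda$ of the positive exponents
equals $\Lambda_*$.
\end{lemma}

\begin{proof}
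For a typical point $x$ and $\tau>0$ consider the Bowen ball
\[
B_T(x,\tau)=\{y:\ d(f^iy,f^ix)\le e^{-\tau T}\text{ for }0\le i\le T\}.
\]
For large $T$ its volume is $\exp(-T(\Lambda+O(\tau)))$. This is the usual volume
estimate of Pesin theory (compare \cite{mn}), and we recall the argument. Use Lyapunov
charts with parameter $\epsilon\ll\tau$. On balls of radius $e^{-\tau T/2}$ along the
orbit segment, $f$ is $C^1$-close to linear maps that preserve the splitting into
unstable and center-stable spaces. Slice the initial ball by discs parallel to the
unstable space. By the graph transform, $f^T$ maps the part of each slice that stays
in these balls into a Lipschitz graph over the unstable space, with Jacobian
$e^{T(\Lambda+O(\epsilon))}$. This gives the upper bound. If the slice passes within
$e^{-2\tau T}$ of $x$, then the image of its intersection with $B_T(x,\tau)$ contains a
graph of radius $e^{-2\tau T}$. This gives the lower bound.

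The same estimate holds for the Bowen balls of $A$, with $\Lambda_*$ in place of
$\Lambda$. For large $T$ the set $h(B_T(x,\tau))$ lies between the Bowen balls of $A$
at $h(x)$ with parameters $2\tau/\theta$ and $\theta\tau/2$. By Lemma~\ref{haar},
$\Lambda=\Lambda_*+O(\tau)$. Let $\tau\to0$.
\end{proof}

We need two more results on continuous linear cocycles over a compact base. By
Schreiber's theorem \cite{sc}, the growth rate is the supremum of the top Lyapunov
exponents of the ergodic measures. By a theorem of Bochi and Gourmelon \cite{bg}, if
the ratio $a_{d+1}/a_d$ of consecutive singular values of the iterates decays
exponentially and uniformly, then there is a dominated splitting whose dominating
bundle has dimension $d$.

\begin{proposition}\label{allgood}
The chamber $\cC$ is good.
\end{proposition}

\begin{proof}
Let $B=e^{-\Lambda_*}\bigwedge^{d_u}Df$. By Lemmas~\ref{index} and~\ref{sum} its top
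exponent is zero for every invariant measure. Hence
$\|B^T(x)\|\le C_\epsilon e^{\epsilon T}$ for all $\epsilon>0$. We show that also
\begin{equation}\label{lower}
\|B^T(x)\|\ge e^{-o(T)}\quad\text{uniformly in }x.
\end{equation}
The argument follows \cite{dg}, with mixing in place of the closing lemma.

We first claim that there is an integer $K$ such that, for all $x$ and all large $T$,
the compact set
\[
Z=\{y:\ d(f^{iKT+j}y,f^jx)\le e^{-T}\text{ for all }i\ge0,\ 0\le j\le T\}
\]
is not empty. Put $q=KT$. Since $f$ is Lipschitz and $\Phi$ is H\"older, it is enough
to find a forward orbit of $A^q$ that stays within $\delta=e^{-K_1T}$ of $h(x)$, for a
suitable constant $K_1$. Apply Theorem~\ref{mixing} to two $\delta^2$-bumps. If $K$ is
large, then for each $w\in\T^N$ there is a vector $v$, $|v|\le\delta^2$, with
$d(A^q(w+v),h(x))\le\delta^2$. Replacing $v$ by its unstable component moves
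$A^q(w+v)$ by $O(q^N\delta^2)$. So, starting from $w_0=h(x)$, we can choose
$v_i\in\fg^u_\cC$ with $|v_i|\le C\delta^2$ such that all the points
$w_{i+1}=A^q(w_i+v_i)$ lie within $\delta/2$ of $h(x)$. The orbit of
$w_0+\sum_{i\ge0}A^{-iq}v_i$ under $A^q$ stays within $C\delta^2$ of the sequence
$w_i$. This proves the claim.

Let $y\in Z$. Identify fibers over nearby points by parallel transport. Since $B$ is
$\beta$-H\"older, a telescoping sum gives
$\|B^T(y)\|\le\|B^T(x)\|+C_\epsilon Te^{(\epsilon-\beta)T}$. The set $Z$ is forward
invariant under $f^q$, so it carries an $f^q$-invariant measure. The top exponent of
$B$ for this measure is zero. Therefore
\[
1\le\sup_Z\|B^q\|\le C_\epsilon e^{\epsilon KT}
\bigl(\|B^T(x)\|+C_\epsilon Te^{(\epsilon-\beta)T}\bigr).
\]
As $\epsilon$ is arbitrarily small and $K$ is fixed, \eqref{lower} follows.

By Lemmas~\ref{index} and~\ref{sum} and Schreiber's theorem, the growth rates of
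$\bigwedge^{d_u-1}Df$ and $\bigwedge^{d_u+1}Df$ are at most $\Lambda_*-\kappa$ and
$\Lambda_*$. With \eqref{lower}, this shows that the singular values of $D_xf^T$
satisfy $a_{d_u}\ge e^{\kappa T-o(T)}$ and $a_{d_u+1}\le e^{o(T)}$, uniformly in $x$.
So there is a dominated splitting $E^{cs}\oplus E^u$ with $\dim E^u=d_u$. The same
argument for $f^{-1}$ gives a dominated splitting $E^s\oplus E^{cu}$ with
$\dim E^s=d_s$. Put $E^c=E^{cs}\cap E^{cu}$. By Lemma~\ref{index}, for every invariant
measure the exponents on $E^s$, $E^c$ and $E^u$ are at most $-\kappa$, zero, and at
least $\kappa$ respectively. Schreiber's theorem makes these bounds uniform.
\end{proof}

The group $G^c$ acts freely on $\T^N$. Otherwise $\fg^c$ would contain a non-zero
rational invariant subspace, and Kronecker's theorem would contradict the ergodicity
of $A$.

\begin{lemma}\label{center}
The group $G^c$ is regular, and its distribution is $E^c$.
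\end{lemma}

\begin{proof}
Fix a non-integer $s\in(1,r)$. Since $Df^{\pm1}$ have growth rate zero on $E^c$, the
center manifold theorem applies in class $C^s$ along each orbit \cite[\S5]{hps}. It
gives discs $P(x)$, tangent to $E^c(x)$ at $x$ and bounded in $C^s$, with the following
property. If the orbit of $y$ stays within a fixed small distance of that of $x$ for
$|j|\le J$, then $d(y,P(x))\le Ce^{-cJ}$.

Let $x$ and $y$ lie in one local leaf of $W^{G^c}$, at a small distance $t$. Then
$h(y)=h(x)+v$ with $v\in\fg^c$ and $|v|\le Ct^\theta$. Since
$|A^jv|\le C(1+|j|)^N|v|$, we may take $J=ct^{-\theta/N}$. In particular
\begin{equation}\label{tangent}
d(y,P(x))\le C\,d(x,y)^s .
\end{equation}
So in a chart all chords of a small local leaf are almost parallel to $E^c$. The local
leaf is a topological disc of dimension $\dim E^c$. By invariance of domain it is a
Lipschitz graph over an open set, which contains a ball of uniform size. By
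\eqref{tangent} and the converse of Taylor's theorem, this graph is uniformly $C^s$ and
tangent to $E^c$.
\end{proof}

\section{Examples}\label{examples}

We prove Theorem~\ref{sharp}. A homeomorphism that commutes with an ergodic toral
automorphism is affine \cite{wa}. So in each case it suffices to exhibit one conjugacy
that lacks the stated regularity.

\begin{proof}[Proof of a)]
Let $g:\R\to\R$ be smooth and zero on $(-\infty,t_0]$, with $t_0$ large. Assume that
$0\le g'\le\epsilon$, and that $g'(t)\to0$ and $g(t)\to\infty$ as $t\to\infty$. Near
the origin of $\T^N$ put $\Phi(x)=e^{g(t)}x$, where $t=-\log|x|$, and extend $\Phi$ by
the identity. Then $\Phi$ is a bi-H\"older homeomorphism and a smooth diffeomorphism
away from $0$. It is not Lipschitz at $0$. Its derivative is
$D_x\Phi=e^{g(t)}(I-g'(t)\Pi_x)$, where $\Pi_x$ is the orthogonal projection onto
$\R x$.

Let $A=\rho_*(n)$ and $\rho(n)=\Phi A\Phi^{-1}$. For $x\neq0$ near $0$, the derivative
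of $\rho(n)$ at $\Phi(x)$ is
\[
e^{g(t')-g(t)}\,(I-g'(t')\Pi_{Ax})\,A\,(I-g'(t)\Pi_x)^{-1},\qquad t'=-\log|Ax| .
\]
Since $|t'-t|$ is bounded, this tends to $A$ as $x\to0$. So $\rho$ is a $C^1$ action.
The same formula shows that it is $O(\epsilon)$-close to $\rho_*$ in $C^1$ on a given
finite generating set.
\end{proof}

\begin{proof}[Proof of b)]
Let $r=p/q$. Let $\rho_0$ be the action on $\T^3$ of a rank two group of totally
positive units of a totally real cubic field. Its non-zero elements are hyperbolic.
Let $e$ be a common eigenvector, with eigenvalue $\lambda(n)>0$, and let $x_1$ be the
corresponding coordinate in a basis of eigenvectors. Put
$\rho_*(n)=\rho_0(qn)\times\rho_0(pn)$.

Let $\phi(x)=x_1^r$ if $r$ is an integer, and $\phi(x)=|x_1|^r$ otherwise. Let
$\psi(x)=\log\log(1/|x|)$, and let $u$ be $\phi\psi$ multiplied by a smooth cutoff
near $0$. Then $u$ is H\"older. It is not $C^r$, because on the $x_1$-axis it is
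$o(|x_1|^s)$ for all $s<r$ and is not $O(|x_1|^r)$.

Put $h(x,y)=(x,y+u(x)e)$ and $\rho=h^{-1}\rho_*h$. With $A=\rho_0(qn)$,
\[
\rho(n)(x,y)=\bigl(Ax,\ \rho_0(pn)y+w(x)e\bigr),\qquad w=\lambda(n)^pu-u\circ A .
\]
Away from $0$ the function $w$ is $C^r$. Near $0$ we have
$\phi\circ A=\lambda(n)^p\phi$, so $w=\lambda(n)^p\phi\cdot(\psi-\psi\circ A)$. The
derivatives of order $j\ge0$ of $\psi-\psi\circ A$ are $o(|x|^{-j})$. Rescaling dyadic
annuli to unit size, we see that $w$ is $C^r$ at $0$ as well. So $\rho$ is a $C^r$
action. For $n\neq0$ the derivative of $\rho(n)$ is block triangular, with constant
hyperbolic diagonal blocks, so $\rho(n)$ is Anosov. The conjugacy $h$ is not $C^r$.
\end{proof}

\section{Assembling the proof}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{The conjugacy is $C^{r-}$.} Restrict to $\Z^2$ as in Section~\ref{defs}. Every
chamber is good, by Corollary~\ref{allanosov} in case i) and by
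Proposition~\ref{allgood} in case ii). In case i) we have $\fg^c=0$.

Let $\chi$ be a non-zero exponent. Choose a ray in $\ker\chi$, and the chamber adjacent
to this ray on which $\chi$ is negative. The space $\fv$ of Section~\ref{wall} then
contains $\fg_\chi$. By Proposition~\ref{cross}, $\Phi$ is uniformly $C^{r-}$ in every
direction of $\fg_\chi$.

Fix a chamber $\cC$. By Lemma~\ref{bernstein}, $\Phi$ is uniformly $C^{r-}$ along the
orbits of $G^s_\cC$ and of $G^u_\cC$. By Lemma~\ref{leafvol} its Jacobian along these
orbits is bounded below. Hence $h$ is uniformly $C^{r-}$ along the stable and unstable
leaves, with invertible derivative along them. If $\fg^c\ne0$, then
Lemma~\ref{center} and Proposition~\ref{key}, with $S=G^c$, $S_0$ trivial and any
$n\in\cC$, show that $h$ is uniformly $C^{r-}$ along the center leaves too.

The derivatives of $h$ along these foliations are continuous on $M$, by the
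Arzel\`a--Ascoli theorem. Nearby points $x,y$ are joined by a short path with one leg
in each foliation, as one sees in $X$. The legs are almost tangent to the
complementary spaces $E^s(x)$, $E^c(x)$, $E^u(x)$, so each has length $O(d(x,y))$. It
follows that $h$ is $C^1$.

The derivative $Dh$ maps $E^s$ and $E^u$ isomorphically onto $\fg^s_\cC$ and
$\fg^u_\cC$. So it is invertible if $\fg^c=0$. If $\fg^c\ne0$, it is invertible because
$|\det Dh|$ is the density of $\Phi_*m$, which is positive by Lemma~\ref{haar}. In
that case, inverting $h$ on the center leaves shows that $\Phi$ is uniformly $C^{r-}$
in the directions of $\fg^c$. Now Lemma~\ref{bernstein}, with $S=G$, shows that $\Phi$
is $C^{r-}$. Thus $h$ is a $C^{r-}$ diffeomorphism.

\emph{The non-resonant case.} We return to the full group $\Z^k$. Let $r$ be finite
and not an integer, and assume that $\chi'\ne r\chi$ for all exponents $\chi,\chi'$.
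Put $l=\lfloor r\rfloor$, and take $s\in(l,r)$ with $s+\beta>r$. For $y\in X$ and
small $v\in\fg$, let $\Phi_y(v)\in T_{\Phi(y)}M$ be the point $\Phi(\exp(v)y)$ written
in normal coordinates at $\Phi(y)$. Let $P_y$ be the Taylor polynomial of $\Phi_y$ of
degree $l$ at $0$, and put
\[
R(y,v)=(D_0\Phi_y)^{-1}\bigl(\Phi_y(v)-P_y(v)\bigr)\in\fg .
\]
We know that $R(y,v)=O(|v|^s)$.

Let $A=\rho_*(n)$, and let $f_y$ be $\rho(n)$ written in normal coordinates. Then
\[
\Phi_{Ay}(Av)=f_y(\Phi_y(v))
=f_y(P_y(v))+D_0f_y\bigl(\Phi_y(v)-P_y(v)\bigr)+O(|v|^{s+\beta}).
\]
The maps $f_y\circ P_y$ are uniformly $C^r$. So they agree up to $O(|v|^r)$ with their
Taylor polynomials of degree $l$, which must be $P_{Ay}\circ A$. Since
$D_0f_y\circ D_0\Phi_y=D_0\Phi_{Ay}\circ A$, we obtain
\begin{equation}\label{rec}
R(Ay,Av)=A\,R(y,v)+O(|v|^r).
\end{equation}

Let $v\in\fg_\chi$, and let $R'$ be the component of $R$ in $\fg_{\chi'}$. Choose $n$
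with $\chi'(n)>r\chi(n)$. Take $s$ so close to $r$ that also $\chi'(n)>s\chi(n)$. Then
\[
b_j=\|A^{-j}|\fg_{\chi'}\|\;\|A^j|\fg_\chi\|^r
\]
decays exponentially, and so does the same expression with $s$ in place of $r$.
Iterate \eqref{rec} for as long as $A^jv$ stays in a fixed small ball. This gives
\[
|R'(y,v)|\le C|v|^r\sum_{j<J}b_j+\bigl|A^{-J}R'(A^Jy,A^Jv)\bigr| .
\]
If $A^jv$ never leaves the ball, the last term tends to $0$ as $J\to\infty$, because
$R=O(|v|^s)$. Otherwise let $J$ be the first exit time. Then
$|R'(A^Jy,A^Jv)|\le C|A^Jv|^r$, so the last term is at most $Cb_J|v|^r$.

Thus $R(y,v)=O(|v|^r)$ for $v$ in any Lyapunov space, uniformly in $y$. By the converse
of Taylor's theorem, the curves $t\mapsto\Phi(\exp(tv)y)$ are uniformly $C^r$. By
Lemma~\ref{bernstein}, $\Phi$ is $C^r$, and hence so is $h$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bp}
L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity.} Cambridge University
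Press, 2007.

\bibitem{bg}
J. Bochi and N. Gourmelon, \emph{Some characterizations of domination.} Math. Z.
{\bf 263} (2009), 221--231.

\bibitem{dk}
D. Damjanovi\'c and A. Katok, \emph{Local rigidity of partially hyperbolic actions I.
KAM method and $\Z^k$ actions on the torus.} Ann. of Math. {\bf 172} (2010),
1805--1858.

\bibitem{dg}
J. DeWitt and A. Gogolev, \emph{Dominated splitting from constant periodic data and
global rigidity of Anosov automorphisms.} Geom. Funct. Anal. {\bf 34} (2024),
1370--1398.

\bibitem{el}
M. Einsiedler and E. Lindenstrauss, \emph{Rigidity properties for commuting
automorphisms on tori and solenoids.} Ergodic Theory Dynam. Systems {\bf 42} (2022),
691--736; arXiv:2101.11120.

\bibitem{fks}
D. Fisher, B. Kalinin and R. Spatzier, \emph{Global rigidity of higher rank Anosov
actions on tori and nilmanifolds.} With an appendix by J. F. Davis. J. Amer. Math.
Soc. {\bf 26} (2013), 167--198.

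\bibitem{fr}
J. Franks, \emph{Anosov diffeomorphisms.} Proc. Sympos. Pure Math. {\bf 14} (1970),
61--93.

\bibitem{go}
A. Gogolev, \emph{Diffeomorphisms H\"older conjugate to Anosov diffeomorphisms.}
Ergodic Theory Dynam. Systems {\bf 30} (2010), 441--456.

\bibitem{gs}
A. Gorodnik and R. Spatzier, \emph{Mixing properties of commuting nilmanifold
automorphisms.} Acta Math. {\bf 215} (2015), 127--159.

\bibitem{hps}
M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds.} Lecture Notes in
Mathematics 583, Springer, 1977.

\bibitem{ksa}
B. Kalinin and V. Sadovskaya, \emph{Periodic data rigidity for cocycles and hyperbolic
automorphisms.} arXiv:2604.13401.

\bibitem{ks}
A. Katok and R. Spatzier, \emph{First cohomology of Anosov actions of higher rank
abelian groups and applications to rigidity.} Publ. Math. IH\'ES {\bf 79} (1994),
131--156.

\bibitem{kr}
S. Krantz, \emph{Lipschitz spaces, smoothness of functions, and approximation theory.}
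Exposition. Math. {\bf 1} (1983), 193--260.

\bibitem{mn}
R. Ma\~n\'e, \emph{A proof of Pesin's formula.} Ergodic Theory Dynam. Systems {\bf 1}
(1981), 95--102.

\bibitem{ma}
A. Manning, \emph{There are no new Anosov diffeomorphisms on tori.} Amer. J. Math.
{\bf 96} (1974), 422--429.

\bibitem{pa}
W. Parry, \emph{Ergodic properties of affine transformations and flows on
nilmanifolds.} Amer. J. Math. {\bf 91} (1969), 757--771.

\bibitem{rh}
F. Rodriguez Hertz, \emph{Global rigidity of certain abelian actions by toral
automorphisms.} J. Mod. Dyn. {\bf 1} (2007), 425--442; arXiv:math/0609651.

\bibitem{rhw}
F. Rodriguez Hertz and Z. Wang, \emph{Global rigidity of higher rank abelian Anosov
algebraic actions.} Invent. Math. {\bf 198} (2014), 165--209.

\bibitem{ru}
D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems.} Publ. Math.
IH\'ES {\bf 50} (1979), 27--58.

\bibitem{sa}
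S. Sandfeldt, \emph{Global rigidity for some partially hyperbolic abelian actions with
1-dimensional center.} arXiv:2401.00654.

\bibitem{sc}
S. J. Schreiber, \emph{On growth rates of subadditive functions for semiflows.}
J. Differential Equations {\bf 148} (1998), 334--350.

\bibitem{wa}
P. Walters, \emph{Conjugacy properties of affine transformations of nilmanifolds.}
Math. Systems Theory {\bf 4} (1970), 327--333.

\bibitem{w}
Z. J. Wang, \emph{Global periodic-data rigidity for irreducible toral automorphisms.}
arXiv:2606.29603.

\end{thebibliography}

\end{document}
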